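\documentclass[notitlepage,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[breaklinks=true]{hyperref}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\coker}{coker}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\la}{\lambda}
\newcommand{\vi}{\varepsilon}
\newcommand{\G}{\Gamma}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
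\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{stand}{Standing Assumption}[section]
\numberwithin{equation}{section}

\begin{document}
\title{Linkage in the BGG Category $\calo$ without a Casimir operator}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 17B67; Secondary: 17B10, 82B23}
\keywords{BGG Category $\calo$, non-symmetrizable Kac--Moody algebra,
Verma module, Kac--Kazhdan theorem, Bethe equations}

\begin{abstract}
This article extends the Kac--Kazhdan theorem on Verma modules to all
Kac--Moody algebras, symmetrizable or not, and all highest weights. We show
that a simple module $L(\mu)$ is a subquotient of a Verma module $M(\la)$
if and only if $M(\mu)$ embeds in $M(\la)$, if and only if $\mu$ is reached
from $\la$ by a chain of solutions of Bethe equations. Solutions with
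coinciding roots are allowed, subject to a local condition.

We then deduce that linkage is preserved by integer dilations about
$-\rho$, and is generated by a family of algebraic hypersurfaces. These are
all hyperplanes exactly when the algebra is symmetrizable. The proofs
replace the Casimir operator by a complex of coherent sheaves on a space
of divisors.
\end{abstract}
\maketitle

\section{Introduction}

In this article we determine which simple modules occur in a Verma module
over an arbitrary Kac--Moody algebra. In the symmetrizable case the answer
is classical, and is given by linear conditions on the highest weight. In
general the conditions are nonlinear. Here is an example, which is proved
in the Appendix.

\begin{prop}\label{Pexample}
Consider the Kac--Moody algebra of the matrix
\[ \begin{pmatrix} 2 & -2 & -1\\ -1 & 2 & -2\\ -2 & -1 & 2 \end{pmatrix}. \]
Let $\beta = \alpha_1 + \alpha_2 + \alpha_3$. Given a weight $\la$ and an
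integer $N \geq 1$, set $\xi_k := \la(h_k) + 1 + N/2$. Then
$M(\la - N\beta)$ embeds in $M(\la)$ whenever
\[ 8(\xi_1^2 + \xi_2^2 + \xi_3^2)
+ 20(\xi_1\xi_2 + \xi_2\xi_3 + \xi_3\xi_1) + 7N^2 = 0. \]
\end{prop}

In \cite{Kh}, Khare studies Category $\calo$ over regular triangular
algebras, a class that includes the enveloping algebras of Kac--Moody
algebras. His results on blocks, projectives, skew group rings and tensor
products are governed by the sets $S^3(\la)$. These are the classes of the
equivalence relation generated by \emph{linkage}, i.e., by the relation
$[M(\la) : L(\mu)] > 0$. Thus the basic problem for a given algebra is to
compute linkage.

This is usually done with central elements. For semisimple Lie algebras it
is the theorem of Verma and Bernstein--Gelfand--Gelfand \cite{BGG}. For
symmetrizable contragredient Lie algebras it is the theorem of Kac and
Kazhdan \cite{KK}, on which the block decomposition in \cite{DGK} rests.
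See also \cite{DT} for infinitesimal Cherednik algebras, and \cite{Go} for
symmetrizable superalgebras.

A non-symmetrizable Kac--Moody algebra has no Casimir operator, and these
arguments do not apply to it. Kumar and Mathieu \cite{Ku,Ma} computed the
characters of its maximal integrable modules by geometric methods, and
Dhillon and Khare \cite{DK} found the weights of its simple modules.
Gorelik and Serganova \cite{GS} computed Shapovalov determinants for one
family of non-symmetrizable superalgebras of finite growth. We know of no
earlier description of the reducible Verma modules over a
non-symmetrizable Kac--Moody algebra.\medskip

Our substitute for the Casimir operator is a system of equations. Write
$\beta = \alpha_{i_1} + \dots + \alpha_{i_n}$, and consider the
\emph{Bethe equations}
\begin{equation}\label{Ebethe}
\frac{\la(h_{i_a})}{y_a} - \sum_{b \neq a}
\frac{\alpha_{i_b}(h_{i_a})}{y_a - y_b} = 0, \qquad 1 \leq a \leq n.
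\end{equation}
They are invariant under scaling, so there is one more equation than there
are unknowns. If the Cartan matrix is symmetrizable, then multiplying the
$a$th equation by $(\alpha_{i_a},\alpha_{i_a}) y_a$ and summing gives the
Kac--Kazhdan equation $2(\la+\rho,\beta) = (\beta,\beta)$. In general there
is no such consequence. Our goal is to show that the solvability of
\eqref{Ebethe} still controls linkage.\medskip

Several ingredients come from earlier work. The rational functions in \S
\ref{Slie} are those of Schechtman and Varchenko \cite{SV}. That solutions
of Bethe equations produce singular vectors is well known in the
symmetrizable case \cite{FFR,RV}; see also \cite{MV}. The transformation
rule in Proposition \ref{Plocal} is that of Miura opers \cite{Fr}. Our
complex is modelled on the constructions in \cite{BD,BFS,FS}, and uses
Koszul's bracket \cite{Ko}. The cover of the Dynkin diagram in Lemma
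\ref{Lpos} is a variant of Webster's unfurling \cite{We}. The new part is
the construction of the complex for a non-symmetrizable matrix, and its use
to recover all of linkage from \eqref{Ebethe}.

\section{Setups - the general and Kac--Moody cases}

We work over $\C$. Fix a complex matrix $A = (a_{ij})_{i,j \in I}$ with $I$
finite, and a realization $(\h, \{\alpha_i\}, \{h_i\})$ with
$\alpha_j(h_i) = a_{ij}$. As in \cite[Chapter 1]{Ka}, let
$\tilde\g = \tilde\n^- \oplus \h \oplus \tilde\n^+$ be the associated Lie
algebra in which $\tilde\n^-$ and $\tilde\n^+$ are free on the $f_i$ and
the $e_i$. Let $\rr = \rr^- \oplus \rr^+$ be its largest ideal meeting $\h$
trivially, and set $\g := \tilde\g/\rr = \n^- \oplus \h \oplus \n^+$. If
$A$ is a generalized Cartan matrix, then $\g$ is the Kac--Moody algebra of
$A$.

Let $Q^+ := \sum_i \mathbb{Z}_{\geq 0}\alpha_i$, let $\Phi^+$ be the set of
positive roots, and fix $\rho$ with $\rho(h_i) = a_{ii}/2$. Let $\sigma$ be
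the anti-involution that fixes $\h$ and exchanges $e_i$ and $f_i$, and let
$M^\vee$ be the restricted dual of $M$, twisted by $\sigma$. The Verma
modules over $\tilde\g$ and $\g$ are $\tilde M(\la)$ and $M(\la)$, with
highest vector $v_\la$ and simple quotient $L(\la)$. A nonzero map
$M(\mu) \to M(\la)$ is injective, and we write $M(\mu) \subset M(\la)$ when
one exists.

\subsection{The main definitions}

For $\gamma \in \Phi^+$ and $\chi \in \h^*$, define a symmetric bilinear
form on $\g_{-\gamma}$ by $b^\chi_\gamma(z,z') := \chi([\sigma z, z'])$.

\begin{stand}\label{St1}
For every $\gamma \in \Phi^+$, the form $b^\chi_\gamma$ is nondegenerate
for some $\chi$.
\end{stand}

\noindent We show in \S \ref{Skm} that this holds for every Kac--Moody
algebra. Call $\chi$ \emph{regular} if all the $b^\chi_\gamma$ are
nondegenerate. Such $\chi$ exist, since $\Phi^+$ is countable.

\begin{definition}\hfill
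\begin{enumerate}
\item A \emph{coloured set} is a finite set $S$ with a map $S \to I$. For
$a \in S$ of colour $i$, write $\alpha_a, h_a, f_a$ for
$\alpha_i, h_i, f_i$. Set $c_{ab} := -\alpha_b(h_a)$. The \emph{degree} of
$S$ is $\beta = \sum_a \alpha_a$.

\item Let $O_S := \C[y_a : a \in S]$, and let $\G_S$ be the group of
colour-preserving permutations of $S$. Points of $X_\beta := \C^S/\G_S$ are
called \emph{divisors of degree $\beta$}. We write them as
$D = \sum_k \gamma_k [z_k]$, with $z_k \in \C$ distinct,
$0 \neq \gamma_k \in Q^+$, and $\sum_k \gamma_k = \beta$. We call $D$
\emph{reduced} if every $\gamma_k$ is a simple root.

\item A \emph{field} is an $\h^*$-valued rational function $V(x)$. Define
\[ V_a := V(y_a)(h_a), \qquad
r_a := \sum_{b \in S \setminus a} \frac{c_{ab}}{y_a - y_b}, \qquad
B_a := V_a + r_a. \]
\end{enumerate}
\end{definition}

\noindent Thus \eqref{Ebethe} reads $B_a = 0$ for the field $\la/x$.
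Whenever a field is given, we tacitly localize $O_S$ and $X_\beta$ away
from its poles, unless stated otherwise. The next definition gives a
meaning to the equations $B_a = 0$ when some of the $y_a$ coincide.

\begin{definition}\label{Dbethe}
Define spaces of rational functions by $F(\emptyset) := \C$ and
\[ F(S) := \sum_{a \in S} (O_S + O_S\, r_a)\, F(S \setminus a). \]
For $S$ of degree $\beta$, the \emph{Bethe module} is the coherent sheaf
\[ \cB^V_\beta := \Big( F(S) \Big/ \sum_{a \in S} O_S\, B_a\,
F(S \setminus a) \Big)^{\G_S} \]
on $X_\beta$. A nonzero divisor $D$ avoiding the poles of $V$ is a
\emph{Bethe divisor for $V$} if the fibre $\cB^V(D)$ of this sheaf is
nonzero.
\end{definition}

Near a reduced divisor, $F(S)$ equals $O_S$ and $\G_S$ acts freely. So a
reduced divisor is a Bethe divisor exactly when it solves the equations
$B_a = 0$. In general, the condition is a rank condition on finitely many
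Taylor coefficients at each point of $D$; see Proposition \ref{Plocal}.

\subsection{The case of Kac--Moody algebras}\label{Skm}

\begin{lemma}\label{Lpos}
Let $A$ be a generalized Cartan matrix, and $\chi$ a dominant integral
weight vanishing on at most one $h_i$. Then $b^\chi_\gamma$ is
nondegenerate, unless $\gamma = \alpha_i$ and $\chi(h_i) = 0$. In
particular, Standing Assumption \ref{St1} holds.
\end{lemma}

\begin{proof}
Define a matrix on $\hat I := I \times \mathbb{Q}_{>0}$ by
\[ \hat a_{(i,s),(j,t)} := \begin{cases}
a_{ij} & \text{if } s a_{ij} = t a_{ji},\\
0 & \text{otherwise.} \end{cases} \]
This is a generalized Cartan matrix with a locally finite diagram. It is
symmetrized by $(i,s) \mapsto s$, and
$\sum_s \hat a_{(i,s),(j,t)} = a_{ij}$.

For finite $J$ with $I \times \{1\} \subset J \subset \hat I$, let $L_J$ be
the simple module for the submatrix on $J$, whose highest weight has
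coordinate $\chi(h_i)$ at $(i,1)$ and zero elsewhere. Its contravariant
form is positive definite on the real form \cite[Theorem 11.7]{Ka}. Hence
$L_J \subset L_{J'}$ for $J \subset J'$. Let $\hat L$ be the union, with
highest vector $v$.

A homogeneous $u \in \hat L$ is killed by $e_p$ and $h_p$ for almost all
$p \in \hat I$, and hence by almost all $f_p$. So we can let $e_i$ and
$f_i$ act by $\sum_s e_{(i,s)}$ and $\sum_s f_{(i,s)}$. Give $v$ the weight
$\chi$, and give $f_{(i,s)}$ the weight $-\alpha_i$. By the formula for the
column sums, $h_i$ then acts by $\sum_s h_{(i,s)}$, so $\hat L$ is a
$\tilde\g$-module. The submodule generated by $v$ has a nondegenerate
contravariant form, so it is $L(\chi)$.

Now $b^\chi_\gamma(z,z) = (zv,zv)$, and by positivity it suffices to show
that $zv \neq 0$ for $0 \neq z \in \g_{-\gamma}$. This is clear in height
one, with the stated exception. Suppose $\hgt \gamma \geq 2$ and $zv = 0$.
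Then each $[e_i,z]$ kills $v$. By \cite[Lemma 1.5]{Ka} and repetition, some
nonzero $[f_j,f_l]$ kills $v$. Applying $e_j$ and $e_l$ gives
$f_l v = f_j v = 0$, contrary to the choice of $\chi$.
\end{proof}

\subsection{Examples}\label{Sex}
The assumption also holds in the following cases.
\begin{enumerate}
\item $A$ is a symmetrizable complex matrix. Then $b^\chi_\gamma$ is
$(\chi,\gamma)$ times a nondegenerate form.

\item All entries of $A$ are real and negative. For an ordering
$w = (a_1, \dots, a_n)$ of $S$, put $f_w := f_{a_n} \cdots f_{a_1}$.
Commuting the $e$'s to the right gives
\[ (f_w v_\chi, f_{w'} v_\chi) = \sum_{\tau \in \G_S} \prod_{a \in S}
\Big( \chi(h_a) + \sum_{b <_w a,\ b <_{\tau w'} a} c_{ab} \Big) \]
in $\tilde M(\chi)$. The product expands as a weighted sum over the rooted
forests on $S$ that are increasing for both orders. If all $\chi(h_i) > 0$,
then all the weights are positive. Each forest contributes a positive
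semidefinite form, and the chains alone contribute a definite one. So the
form is positive definite. Hence $\rr = 0$, the assumption holds, and each
$\tilde M(-\alpha_i)$ is simple.

\item $A$ is \emph{very general}, i.e., it avoids a certain countable union
of hypersurfaces. Indeed, the three conclusions in (2) follow from the
nonvanishing of countably many polynomials in the $a_{ij}$, and (2) shows
that these polynomials are nonzero.
\end{enumerate}

\section{Summary of results}

Standing Assumption \ref{St1} is in force from now on. The following is our
main result.

\begin{theorem}\label{Tmain}
For $\la,\mu \in \h^*$, the following are equivalent:
\begin{enumerate}
\item $[M(\la) : L(\mu)] > 0$.
\item $M(\mu) \subset M(\la)$.
\item There are weights $\la = \la_0 > \la_1 > \dots > \la_k = \mu$, with
$k \geq 0$, such that for each $j$, the field $\la_{j-1}/x$ has a Bethe
divisor of degree $\la_{j-1} - \la_j$ supported in $\C^\times$.
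\end{enumerate}
\end{theorem}

\noindent We call a sequence as in (3) a \emph{Bethe chain}. Thus $M(\la)$
is simple if and only if $\la/x$ has no Bethe divisor in $\C^\times$, and
$S^3(\la)$ is the class of $\la$ under the equivalence relation generated
by Bethe chains. The next statement mentions only Verma modules.

\begin{theorem}[Dilation]\label{Tdilate}
If $M(\mu - \rho) \subset M(\la - \rho)$, then
$M(N\mu - \rho) \subset M(N\la - \rho)$ for every integer $N \geq 1$.
\end{theorem}

For $0 \neq \beta \in Q^+$, the set
$R_\beta := \{ \la : M(\la - \beta) \subset M(\la) \}$ is Zariski closed in
$\h^*$. Let $P_\beta$ be the square-free polynomial on $\h^*$, defined up
to a scalar, such that $P_\beta(\la + \rho - \beta/2) = 0$ cuts out the
union of the components of $R_\beta$ of codimension one.

\begin{theorem}\label{Tkk}\hfill
\begin{enumerate}
\item The conditions of Theorem \ref{Tmain} hold if and only if there are
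weights $\la = \la_0 > \dots > \la_k = \mu$ such that
$P_{\beta_j}(\la_{j-1} + \rho - \beta_j/2) = 0$ for all $j$, where
$\beta_j := \la_{j-1} - \la_j$.

\item $P_\beta(\xi)$ divides $P_{N\beta}(N\xi)$ for all $N \geq 1$.
\end{enumerate}
Now suppose that $A$ is a generalized Cartan matrix.
\begin{enumerate}
\setcounter{enumi}{2}
\item If $\beta$ is a multiple of a real root $\gamma$, then
$P_\beta(\xi) = \xi(\gamma^\vee)$. Otherwise $P_\beta$ is constant unless
$\beta$ is an imaginary root.

\item All the $P_\beta$ are products of linear factors if and only if $A$
is symmetrizable.
\end{enumerate}
\end{theorem}

Our last result counts Bethe divisors, and limits the nonreduced ones.

\begin{theorem}\label{Tcount}\hfill
\begin{enumerate}
\item If $V$ is a polynomial field of degree $m$ with regular leading
coefficient, then
\[ \sum_{\beta \in Q^+} (\dim_\C \cB^V_\beta)\, e^{-\beta}
= \prod_{\gamma \in \Phi^+} (1 - e^{-\gamma})^{-m \dim \g_\gamma}. \]

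\item If $\sum_k \gamma_k [z_k]$ is a Bethe divisor for some field, then
$M(-\gamma_k) \subset M(0)$ for all $k$.

\item If $A$ is very general or has negative entries, then every Bethe
divisor is reduced.
\end{enumerate}
\end{theorem}

\begin{remark}
The Shapovalov determinant in degree $\eta$ vanishes exactly on
$\bigcup_{\beta \leq \eta} R_\beta$. So its irreducible factors are those
of the $P_\beta(\la + \rho - \beta/2)$ with $\beta \leq \eta$. We do not
compute their exponents, nor the values of the multiplicities
$[M(\la) : L(\mu)]$.
\end{remark}

\noindent The theorems are proved in \S \ref{Sfinal}, except for Theorem
\ref{Tkk}(4), which is shown in the Appendix.

\section{The Bethe complex}

We start by exhibiting $\cB^V_\beta$ as the zeroth homology of a complex.
It is a Koszul complex for the $B_a$, with prescribed poles along the
diagonals.

Let $\cE(S)$ be the exterior algebra on generators $\vi_a$ ($a \in S$) over
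$\C(y_a : a \in S)$, and put $\partial_a := \partial/\partial\vi_a$. The
\emph{homological degree} is the number of $\vi$'s. Define
\[ d = d_V := d'_V + d'', \qquad
d'_V := \sum_a V_a \partial_a, \qquad d'' := \sum_a r_a \partial_a. \]
For disjoint $S,T$ and $g \in \cE(S)$, $g' \in \cE(T)$, define
\[ \Delta_{S,T} := \sum_{a \in S,\, b \in T}
\frac{c_{ab}\partial_a - c_{ba}\partial_b}{y_a - y_b}, \qquad
\{g,g'\} := \Delta_{S,T}(gg'). \]
Products below are always of elements on disjoint sets, apart from
coefficients in $O_S$.

All these operators are odd derivations, linear over the rational
functions, and any two of them anticommute. In particular $d^2 = 0$. The
differential on $S \sqcup T$ is the sum of $\Delta_{S,T}$ and the
differentials on $S$ and $T$. So the bracket is a derivation in each
argument, and with the Koszul signs,
\begin{equation}\label{Epairs}
d(g_1 \cdots g_k) = \sum_j \pm (dg_j) \prod_{l \neq j} g_l
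+ \sum_{j < j'} \pm \{g_j, g_{j'}\} \prod_{l \neq j,j'} g_l.
\end{equation}
If $\theta,\theta'$ have homological degree one and $f$ has homological
degree zero, then
\begin{align}
\{\{\theta,\theta'\}, g\} &= \{\theta,\{\theta',g\}\}
- \{\theta',\{\theta,g\}\}, \label{Ejacobi}\\
d(\{\theta,\theta'\} f) &= d(\theta\, d(\theta' f))
- d(\theta'\, d(\theta f)). \label{Eaction}
\end{align}
Indeed, numbering the three sets in order, both sides of \eqref{Ejacobi}
equal $(\Delta_{13} + \Delta_{23})\Delta_{12}(\theta\theta' g)$. For
\eqref{Eaction}, apply $d$ to
$d(\theta\theta' f) = \theta' d(\theta f) - \theta\, d(\theta' f)
+ \{\theta,\theta'\} f$.

\begin{definition}\hfill
\begin{enumerate}
\item Put $\cG(\{a\}) := \C\vi_a \oplus \C 1$, and
$\cG(S) := \sum_a \{\vi_a, \cG(S \setminus a)\}$ for $|S| \geq 2$. Write
$\cG(S) = \cL(S) \oplus \cN(S)$ for its parts of homological degree one and
zero.

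\item Put $\cG^\circ(S) := \cL(S) + \sum_{a \in S} y_a^{-1}\cN(S)$.

\item The \emph{Bethe complexes} are
\[ K(S) := \sum_\pi O_S \prod_{T \in \pi} \cG(T), \qquad
K^\circ(S) := \sum_\pi O_S \prod_{T \in \pi} \cG^\circ(T), \]
where $\pi$ runs over the set partitions of $S$. In either one, $\cF^k$ is
the submodule given by the partitions with at least $k$ blocks.

\item For $S$ of degree $\beta$, the $\G_S$-invariants in these spaces are
denoted by $\cL_\beta$, $\cN_\beta$, $K_\beta$, and $K^\circ_\beta$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{Lsplit}\hfill
\begin{enumerate}
\item $\{\cG(S),\cG(T)\} \subset \cG(S \sqcup T)$,
$\ \partial_a \cG(S) \subset \cN(S)$, and $d''\cG(S) = 0$.

\item Given $g \in \cG(S)$, there are elements
$g_T = -g_{S \setminus T} \in \cG(T)\cG(S \setminus T)$, for
$\emptyset \neq T \subsetneq S$, such that for all $a,b \in S$,
\[ (y_a - y_b)\, g = \sum_{T\,:\ a \in T,\ b \notin T} g_T. \]
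\end{enumerate}
\end{lemma}

\begin{proof}\hfill
\begin{enumerate}
\item The bracket is symmetric up to sign, and vanishes on two elements of
homological degree zero. So the first inclusion follows from
\eqref{Ejacobi} by induction. The other two statements also follow by
induction, since $\Delta_{S,T}$ anticommutes with $\partial_a$ and with the
operators $d''$ on $S$ and $T$, and has square zero.

\item We use induction on $|S|$. Let $g = \{\vi_p, g'\}$ with
$g' \in \cG(S')$ and $S' = S \setminus p$. Put
\[ g_{\{p\}} := \sum_{b \in S'}
(c_{pb}\partial_p - c_{bp}\partial_b)(\vi_p g'), \qquad
g_{T \cup p} := \Delta_{p,T}(\vi_p g'_T) \]
for $\emptyset \neq T \subsetneq S'$, and $g_T := -g_{S \setminus T}$ if
$p \notin T$. By the first part, these lie in the required spaces.

We have $g_{T \cup p} + g_T = \{\vi_p, g'_T\}$, which gives the formula for
$a,b \in S'$. For $a = p$, substitute
\[ \frac{y_p - y_b}{y_p - y_{b'}} = 1 + \frac{y_{b'} - y_b}{y_p - y_{b'}} \]
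in $(y_p - y_b)\Delta_{p,S'}(\vi_p g')$. The first terms sum to
$g_{\{p\}}$. By the formula for $g'$, the second terms sum to
$\sum_T g_{T \cup p}$, over the nonempty $T \subset S' \setminus b$. The
case $b = p$ follows by antisymmetry. \qedhere
\end{enumerate}
\end{proof}

By \eqref{Epairs} and the lemma, $d_V$ preserves $K(S)$ wherever $V$ is
regular. Similarly, $d_{\la/x}$ preserves $K^\circ(S)$, \emph{without}
localizing at $x = 0$. We write $K^V_\beta$ and $K^\circ_\beta(\la)$ for
the resulting complexes of invariants. The latter is a complex of coherent
sheaves on all of $X_\beta$. In both cases, $d'$ preserves the filtration
$\cF$.

\begin{lemma}\label{Lh0}
$H_0(K^V_\beta) = \cB^V_\beta$.
\end{lemma}

\begin{proof}
We first show by induction on $|S|$ that $K(S)$ equals $F(S)$ in
homological degree zero. It contains $F(S)$, because
$r_a f = \{\vi_a, f\}$. Conversely, take a product $g_1 \cdots g_k$ with
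$g_j \in \cN(T_j)$, and use a second induction, on $|T_1|$. If
$T_1 = \{a\}$, then the product lies in $F(S \setminus a)$. Otherwise we
may take $g_1 = \{\vi_a, g'_1\}$. Then the product differs from
$r_a g'_1 g_2 \cdots g_k \in F(S)$ by products with first factor $g'_1$.

Next, the image of $d$ in $F(S)$ is spanned over $O_S$ by the elements
$d(\theta f)$, with $\theta \in \cL(T)$ and $f \in F(S \setminus T)$. By
\eqref{Eaction} and induction on $|T|$, it is already spanned by the
elements $d(\vi_a f) = B_a f$.
\end{proof}

The sums $\bigoplus_\beta K_\beta$ and $\bigoplus_\beta K^\circ_\beta$ are
supercommutative algebras under the shuffle product
\[ (gg')(S) := \sum_{S = T \sqcup T'} g(T)\, g'(T'), \]
where $T$ and $T'$ have the degrees of $g$ and $g'$. The bracket is
symmetrized in the same way, and \eqref{Epairs}--\eqref{Eaction} remain
valid. Put $\cL := \bigoplus_\gamma \cL_\gamma$ and
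$\cN := \bigoplus_\gamma \cN_\gamma$. For $\chi \in \h^*$, define
$\partial_\chi := \sum_a \chi(h_a)\partial_a : \cL_\gamma \to \cN_\gamma$.

\begin{prop}\label{Ppbw}\hfill
\begin{enumerate}
\item In $K(S)$, we have
\[ \cF^k/\cF^{k+1} \cong \bigoplus_{|\pi| = k}\ \bigotimes_{T \in \pi}
\big( \cL(T)[x_T] \oplus \cN(T)[x_T] \big), \]
where $y_a$ acts by $x_T$ for $a \in T$. The same holds in $K^\circ(S)$,
with $x_T^{-1}\cN(T)[x_T]$ in place of $\cN(T)[x_T]$.

\item Consequently,
\begin{align*}
\gr \textstyle\bigoplus_\beta K_\beta
&= \textstyle\bigwedge(\cL[x]) \otimes \Sym(\cN[x]),\\
\gr \textstyle\bigoplus_\beta K^\circ_\beta
&= \textstyle\bigwedge(\cL[x]) \otimes \Sym(x^{-1}\cN[x]),
\end{align*}
and $\gr d'_{\chi x^m}$ is the Koszul differential of the map
$x^m \partial_\chi$.

\item Suppose $D,D'$ have degrees $\beta,\beta'$ and disjoint supports.
Then the completion of $K_{\beta + \beta'}$ at $D + D'$ is that of
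$K_\beta \boxtimes K_{\beta'}$ at $(D,D')$. The same holds for $K^\circ$.
Moreover, $K^\circ = K$ near any divisor supported in $\C^\times$.
\end{enumerate}
\end{prop}

\begin{proof}\hfill
\begin{enumerate}
\item Consider a product attached to a partition with $k$ blocks, and let
$a,b$ lie in one block. By Lemma \ref{Lsplit}, multiplication by
$y_a - y_b$ sends the product into $\cF^{k+1}$. Also, for $g \in \cN(T)$
and $a,b \in T$, the element $g/y_b - g/y_a$ is a sum of products of two
elements of $\cG^\circ$. So the right side surjects onto
$\cF^k/\cF^{k+1}$.

For injectivity, fix $\pi$ with $k$ blocks, and let $z \in \C^S$ be a
general point that is constant on its blocks. Every element of $\cG(T)$ is
a linear combination of terms $\prod (y_a - y_b)^{-1}$, taken over the
edges of a spanning tree of $T$, times $1$ or some $\vi_a$. A forest with
at least $k$ components has $|S| - k$ edges inside the blocks of $\pi$ only
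if its components are these blocks. So the map
\[ g \mapsto \lim_{s \to 0} s^{|S| - k} g(z + s\eta), \]
with values functions of $z$ and $\eta \in \C^S$, is defined on $\cF^k$,
and kills $\cF^{k+1}$ and the terms of the other partitions. It sends
$\varphi(y) \prod_T g_T$ to $\varphi(z) \prod_T g_T(\eta)$, so it is
injective on the summand of $\pi$.

\item Take $\G_S$-invariants in the first part.

\item Write $S = S_1 \sqcup S_2$ according to $D$ and $D'$. For $a \in S_1$
and $b \in S_2$, the function $y_a - y_b$ is locally a unit. Hence by the
first part, a factor whose block meets both sets is a combination of
products over smaller blocks. So locally $K(S) = O_S K(S_1) K(S_2)$, which
is the external tensor product. Now take invariants, and use that
$X_\beta \times X_{\beta'} \to X_{\beta + \beta'}$ is \'etale at $(D,D')$.
The proof for $K^\circ$ is the same, and the last assertion is clear.
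\qedhere
\end{enumerate}
\end{proof}

Finally, we grade the complexes. If $g \in \cE(S)$ has homological degree
$k$ and is homogeneous of degree $l$ in the $y_a$, its \emph{level} is
$l + |S| - k$. Thus $\cG^\circ(S)$ has level zero, and $K^\circ(S)$ lives
in nonnegative levels. The operator $d''$ preserves the level, and
$d'_{\chi x^m}$ raises it by $m+1$. In particular, $K^\circ_\beta(\la)$ is
a graded complex.

\section{Lie algebra homology}\label{Slie}

We now relate the Bethe complex to $\g$. The space $\cL$ is a Lie algebra,
generated by the elements $\theta_i := \vi_a \in \cL_{\alpha_i}$. So
$f_i \mapsto \theta_i$ defines a surjection $\tilde\n^- \to \cL$, which we
write as $z \mapsto \theta_z$.

\begin{prop}\label{Plie}\hfill
\begin{enumerate}
\item The map $z \mapsto \theta_z$ induces an isomorphism $\n^- \to \cL$.

\item There are isomorphisms $\cN_\gamma \cong (\g_{-\gamma})^*$, under
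which $\partial_\chi$ becomes $b^\chi_\gamma$.

\item The level zero part of $K^\circ_\beta(\la)$ is the part of weight
$\la - \beta$ of the Chevalley--Eilenberg complex
$\bigwedge(\n^-) \otimes M(\la)^\vee$. Thus its $k$th homology is dual to
$H^k(\n^+, M(\la))_{\la - \beta}$.
\end{enumerate}
\end{prop}

\begin{proof}
Identify each $\tilde M(\la)^\vee$ with the graded dual $\tilde C$ of
$U(\tilde\n^-)$. This is a commutative algebra under the shuffle product.
It contains $C := U(\n^-)^* = M(\la)^\vee$ as a subalgebra. If $C_+$ is the
augmentation ideal of $C$, then $C_+/C_+^2 = (\n^-)^*$.\medskip

\noindent {\bf Step 1.} We realize $\tilde C$ by rational functions. For an
ordering $w = (a_1, \dots, a_n)$ of $S$, put $y_{a_0} := 0$ and
\[ \omega_w := \prod_{p=1}^n \frac{1}{y_{a_p} - y_{a_{p-1}}}, \qquad
\iota(\varphi) := \sum_w \varphi(f_w)\, \omega_w \quad
(\varphi \in \tilde C). \]
The iterated residue at $y_{a_1} = 0$, then $y_{a_2} = 0$, and so on, picks
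out $\omega_w$. So $\iota$ is injective. For $a \notin S$, let $w^q$ be
obtained from $w$ by inserting $a$ just after $a_q$. A telescoping sum
gives
\begin{equation}\label{Einsert}
\frac{\omega_w}{y_a - y_{a_p}} = \sum_{q \geq p} \omega_{w^q}.
\end{equation}
Iterating this, $\omega_w \omega_{w'}$ is the sum of $\omega_{w''}$ over
all shuffles $w''$ of $w$ and $w'$. Hence $\iota$ is an algebra map.
Moreover,
\[ e_i f_w v_\la = \sum_{a \text{ of colour } i}
\Big( \la(h_i) + \sum_{b <_w a} c_{ab} \Big) f_{w \setminus a} v_\la. \]
Together with \eqref{Einsert}, this shows that
$\iota(f_i \varphi) = d_{\la/x}(\theta_i\, \iota(\varphi))$ for
$\varphi \in \tilde M(\la)^\vee$. By \eqref{Eaction}, it follows that
\begin{equation}\label{Eiota}
\iota(z\varphi) = d_{\la/x}(\theta_z\, \iota(\varphi)) \qquad
\text{for all } z \in \tilde\n^-.
\end{equation}

\noindent {\bf Step 2.} Let $C'$ be the part of
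$\bigoplus_\beta K^\circ_\beta$ of level zero and homological degree zero.
We claim that $\iota(C) = C'$.

Let $\varphi_i \in C$ be dual to $f_i$, so that
$\iota(\varphi_i) = 1/y_a$. By Proposition \ref{Ppbw}, the algebra $C'$ is
generated by the elements
\[ \{\theta_{i_n}, \{ \dots \{\theta_{i_2},
\iota(\varphi_{i_1})\} \dots \}\}. \]
By \eqref{Eiota} with $\la = 0$, these are the images of the elements
$f_{i_n} \cdots f_{i_2} \varphi_{i_1} \in M(0)^\vee$. Suppose that a root
vector $z \in \n^-$ is annihilated by all these functionals. Then all its
iterated brackets of height one with the $e_i$ vanish, so $z = 0$ by
\cite[Lemma 1.5]{Ka}. Hence the functionals span $C_+/C_+^2$, and generate
$C$. This proves the claim.

It follows that $(\n^-)^* = C_+/C_+^2 \cong x^{-1}\cN$. By \eqref{Eiota},
this isomorphism sends the class of $z \cdot 1 \in M(\chi)^\vee$ to
$x^{-1}\partial_\chi \theta_z$. That class is the functional
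$b^\chi_\gamma(z,-)$. So (2) will follow from (1). By Standing Assumption
\ref{St1}, we also see that $\theta_z = 0$ implies $z \in \rr^-$.\medskip

\noindent {\bf Step 3.} We show that $\theta_z = 0$ for $z \in \rr^-$.
Write any $z \in \tilde\n^-$ uniquely as $\sum_i z_i f_i$, with
$z_i \in U(\tilde\n^-)$. We claim that for $a$ of colour $i$,
\begin{equation}\label{Efox}
\partial_a \theta_z = \iota(z_i \cdot 1)\big( (y_b - y_a)_{b \neq a} \big),
\qquad \text{where } 1 \in \tilde M(-\alpha_i)^\vee.
\end{equation}
This is clear for $z = f_j$. For the inductive step, note that
$[f_j,z]_i = f_j z_i - \delta_{ij} z$, while
\[ \partial_a \theta_{[f_j,z]} = \sum_{b \neq a \text{ of colour } j}
\{\vi_b, \partial_a \theta_z\} - \delta_{ij} \{\theta_z, 1_a\}, \]
with $1_a = 1 \in \cE(\{a\})$. The point $y_a$ acts on the other points as
the field $-\alpha_i/(x - y_a)$. So by \eqref{Eiota}, the two terms
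correspond to $f_j z_i \cdot 1$ and $-\delta_{ij} z \cdot 1$. This proves
\eqref{Efox}.

The maximal submodule of $\tilde M(0)$ is
$\bigoplus_i \tilde M(-\alpha_i)$, and $z v_0$ has the components
$z_i v_{-\alpha_i}$. The kernel of $\tilde M(0) \to M(0)$ contains
$\rr^- v_0$, and has no vectors of weight $-\alpha_i$. So for
$z \in \rr^-$, each $z_i v_{-\alpha_i}$ lies in a proper submodule. Since
$1$ generates a copy of $L(-\alpha_i)$, we get $z_i \cdot 1 = 0$. By
\eqref{Efox}, $\theta_z = \sum_a \vi_a \partial_a \theta_z = 0$. This
proves (1) and (2).\medskip

\noindent {\bf Step 4.} By Proposition \ref{Ppbw}, the level zero part of
$\bigoplus_\beta K^\circ_\beta$ is $\bigwedge(\cL) \otimes C'$, which we
have identified with $\bigwedge(\n^-) \otimes M(\la)^\vee$. By
\eqref{Epairs} and \eqref{Eiota}, $d$ is the Chevalley--Eilenberg
differential.
\end{proof}

\section{The first setup - fields without poles}

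We first study divisors that avoid the poles of the field. Suppose that a
field $\Lambda$ has a simple pole at $z$ with residue $-\gamma$, where
$0 \neq \gamma \in Q^+$. Define
\[ \cB_z(\Lambda) := \cB^{\Lambda + \gamma/(x - z)}(\gamma[z]). \]

\begin{prop}\label{Plocal}\hfill
\begin{enumerate}
\item Let $D = \sum_k \gamma_k[z_k]$ avoid the poles of $V$, and put
$\Lambda := V - \sum_k \gamma_k/(x - z_k)$. Then
$\cB^V(D) \cong \bigotimes_k \cB_{z_k}(\Lambda)$.

\item If $\phi$ is a polynomial with $\phi(w) = z$ and $\phi'(w) \neq 0$,
then $\cB_z(\Lambda) \cong \cB_w(\Lambda^\phi)$, where
\[ \Lambda^\phi := \phi' \cdot (\Lambda \circ \phi)
+ \rho\, \phi''/\phi'. \]

\item If $\cB_z(\Lambda) \neq 0$, then $\gamma[1]$ is a Bethe divisor for
the zero field.
\end{enumerate}
\end{prop}

\begin{proof}\hfill
\begin{enumerate}
\item Use Lemma \ref{Lh0} and Proposition \ref{Ppbw}(3). On the $k$th
tensor factor, $d$ acts as the differential for the field
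$V(x) - \sum_b \alpha_b/(x - y_b)$, where $b$ runs over the points near the
other $z_l$. The Taylor coefficients of this field at $z_k$ are symmetric
functions in each group of points. So in the fibre at $D$, we may replace
each $y_b$ by its $z_l$.

\item Put $V := \Lambda + \gamma/(x - z)$. The substitution
$y_a \mapsto \phi(y_a)$ is a $\G_S$-equivariant isomorphism of completed
local rings. The function
\[ \kappa(x,y) := \frac{\phi'(x)}{\phi(x) - \phi(y)} - \frac{1}{x - y} \]
is regular at $(w,w)$, and $\kappa(x,x) = \phi''(x)/2\phi'(x)$. Up to the
unit $\phi'(y_a)$, the substitution sends $r_a$ to
$r_a + \sum_{b \neq a} c_{ab}\, \kappa(y_a,y_b)$. So by Definition
\ref{Dbethe} and induction, it identifies the two completions of $F(S)$. Up
to the same unit, it sends $B_a$ to the corresponding function for the
field
\[ \phi'(x) V(\phi(x)) - \sum_{b \in S} \alpha_b\, \kappa(x,y_b)
+ 2\rho\, \kappa(x,x). \]
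In the fibre we may again set $y_b = w$. The field then becomes
$\Lambda^\phi + \gamma/(x - w)$.

\item We may take $z = 0$. By the second part, $\gamma[0]$ is a Bethe
divisor for $tV(tx)$ whenever $t \neq 0$. The fibre depends only on
finitely many Taylor coefficients of the field, so it is the cokernel of a
matrix that is polynomial in $t$. Hence it is also nonzero at $t = 0$. Now
translate. \qedhere
\end{enumerate}
\end{proof}

Fix a regular $\chi$ and an integer $m \geq 0$. Let $\cV$ be the affine
space of tuples of polynomials
$V(h_i) = \chi(h_i) x^m + \text{(lower terms)}$, $i \in I$. These tuples
determine the differentials $d_V$, and we get a complex
$\mathbb{K} := K_\beta \otimes \C[\cV]$ on $X_\beta \times \cV$.

\begin{prop}\label{Pflat}\hfill
\begin{enumerate}
\item $H_k(\mathbb{K}) = 0$ for $k > 0$, and $H_0(\mathbb{K})$ is a free
$\C[\cV]$-module. Its rank is the coefficient of $e^{-\beta}$ in
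$\prod_\gamma (1 - e^{-\gamma})^{-m \dim \g_\gamma}$.

\item Let $V$ be any field, and $D \neq 0$ a divisor avoiding its poles.
Then $K^V_\beta$ is exact at $D$ if and only if $D$ is not a Bethe divisor
for $V$.

\item Let $Z_\beta$ be the variety of pairs $(D,\la)$, where $D$ is a Bethe
divisor for $\la/x$ of degree $\beta$ supported in $\C^\times$. Every
component of $Z_\beta$ has dimension at least $\dim \h$.
\end{enumerate}
\end{prop}

\begin{proof}\hfill
\begin{enumerate}
\item Give $\mathbb{K}$ the increasing filtration by the level plus $m+1$
times the homological degree. It is bounded below and exhaustive, and the
associated graded differential is $d'_{\chi x^m}$. Now pass to the finite
filtration $\cF$. By Proposition \ref{Ppbw}, we obtain $\C[\cV]$ tensored
with the Koszul complex of $x^m \partial_\chi : \cL[x] \to \cN[x]$. By
Proposition \ref{Plie}, $\partial_\chi$ is bijective. So this Koszul
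complex has homology $\Sym(\cN[x]/x^m\cN[x])$, in homological degree zero
only. Both spectral sequences therefore degenerate.

\item One implication is Lemma \ref{Lh0}. For the other, take
$m \geq \hgt \beta$. For a divisor $D'$, let $Y_i(x)$ be the monic
polynomial whose roots are its points of colour $i$. Define
$V^{D'} \in \cV$ by
\[ V^{D'}(h_i) := \big( V(h_i) \bmod Y_i \big)
+ \chi(h_i)\, x^{m - \deg Y_i}\, Y_i. \]
This depends regularly on $D'$ away from the poles of $V$, and gives the
same functions $V_a$ as $V$ does. So $K^V_\beta$ is the restriction of
$\mathbb{K}$ to the graph of $D' \mapsto V^{D'}$.

If $\cB^V(D) = 0$, then $\mathbb{K}$ is exact near $(D,V^D)$, by the first
part and Nakayama's lemma. The graph is cut out by the coordinates of $\cV$
minus functions of $D'$. These form a regular sequence on every term of
$\mathbb{K}$, so the restriction remains exact.

\item By the first part, the support of $H_0(\mathbb{K})$ has pure
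codimension $\hgt \beta$ in the affine space $X_\beta \times \cV$. Now
$Z_\beta$ is its preimage under $(D,\la) \mapsto (D, (\la/x)^D)$. So every
component of $Z_\beta$ has codimension at most $\hgt \beta = \dim X_\beta$.
\qedhere
\end{enumerate}
\end{proof}

\section{The second setup - a simple pole}

We now allow points to approach the pole of $\la/x$. Let $o := \beta[0]$ be
the vertex of the cone $X_\beta$, where $\beta \neq 0$. The first lemma
says that the homology of $K^\circ_\beta(\la)$ is determined away from the
vertex.

\begin{lemma}\label{Lvertex}
The map
$K^\circ_\beta(\la) \to R\Gamma(X_\beta \setminus o, K^\circ_\beta(\la))$
is a quasi-isomorphism in all nonnegative levels. In particular, if
$K^\circ_\beta(\la)$ is exact away from $o$, then it is exact.
\end{lemma}

\begin{proof}
It suffices to show that the local cohomology at $o$ of each term lies in
negative levels. By Proposition \ref{Ppbw}, $K^\circ(S)$ has a finite
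filtration whose subquotients are sums of free modules over polynomial
rings $\C[x_T : T \in \pi]$, generated in level zero. The local cohomology
of such a module lies in levels at most $-|\pi| < 0$. Finally,
$K^\circ_\beta$ is a direct summand of $K^\circ(S)$.
\end{proof}

\begin{lemma}\label{Lboundary}
Let $D \neq 0$ be supported in $\C^\times$, of degree $\beta - \beta_0$.
Suppose that $K^\circ_\beta(\la)$ is not exact at $\beta_0[0] + D$. Then
$K^\circ_{\beta_0}(\la)$ is not exact, and $D$ is a Bethe divisor for
$(\la - \beta_0)/x$.
\end{lemma}

\begin{proof}
Put $\beta_1 := \beta - \beta_0$, and write $S = S_0 \sqcup S_1$
accordingly. By Proposition \ref{Ppbw}(3), the completed stalk is
\[ \prod_{l \geq 0} (K^\circ_{\beta_0})_l \otimes \widehat K, \]
where $l$ is the level and $\widehat K$ is the completion of $K_{\beta_1}$
at $D$. Expand $\Delta_{S_0,S_1}$ in powers of the $y_a$, $a \in S_0$. The
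only part that does not raise $l$ is
\[ \sum_{a \in S_0,\, b \in S_1} \frac{c_{ba}}{y_b}\, \partial_b
= -\sum_{b \in S_1} \frac{\beta_0(h_b)}{y_b}\, \partial_b. \]
So for the complete decreasing filtration by $l$, the associated graded
complex is the tensor product of $K^\circ_{\beta_0}(\la)$ and
$(\widehat K, d_{(\la - \beta_0)/x})$. If either factor were exact, the
completed stalk would be exact too. Now use Proposition \ref{Pflat}(2).
\end{proof}

\begin{prop}\label{Pchain}
If $K^\circ_\beta(\la)$ is not exact, then there is a Bethe chain from
$\la$ to $\la - \beta$.
\end{prop}

\begin{proof}
Use induction on $\hgt \beta$; the case $\beta = 0$ is trivial. For
$\beta \neq 0$, Lemma \ref{Lvertex} shows that the complex is not exact at
some point $\beta_0[0] + D \neq o$. Lemma \ref{Lboundary} gives the last
step of the chain, and induction gives the others.
\end{proof}

\begin{prop}\label{Pembed}
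If $\la/x$ has a Bethe divisor $D$ of degree $\beta$ supported in
$\C^\times$, then $M(\la - \beta) \subset M(\la)$.
\end{prop}

\begin{proof}
Use induction on $\hgt \beta$. Let $Z \subset X_\beta$ be the support of
the homology of $K^\circ_\beta(\la)$. It is a closed cone containing $D$.
\medskip

\noindent {\bf Case 1.} Some point of $Z$ has both zero and nonzero
coordinates. By Lemma \ref{Lboundary} and Proposition \ref{Pchain}, there
is a Bethe chain from $\la$ to $\la - \beta$ with at least two steps. By
induction each step gives an embedding, and we compose these.\medskip

\noindent {\bf Case 2.} Otherwise, $\prod_a y_a$ vanishes on $Z$ only at
$o$. Then $\dim Z = 1$, so $Z \setminus o$ is a finite disjoint union of
$\C^\times$-orbits. In particular it is affine, so the homology sheaves
have no higher cohomology on $X_\beta \setminus o$. By Proposition
\ref{Plie} and Lemmas \ref{Lh0} and \ref{Lvertex},
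\[ \Hom_\g(M(\la - \beta), M(\la))^* \cong
\bigoplus_{\Omega} \Gamma(\cB_\Omega)_0. \]
Here $\Omega$ runs over the orbits, $\cB_\Omega$ is the summand of
$\cB^{\la/x}_\beta$ supported on $\Omega$, and the subscript $0$ is the
level.

Let $\mu_N \subset \C^\times$ be the stabilizer of $D$. Restriction to the
reduced orbit shows that the summand containing $D$ surjects onto the
$\mu_N$-invariants of
\[ \cB^{\la/x}(D) = \bigotimes_k \cB_{z_k}(\Lambda) \neq 0. \]
The action of $t \in \C^\times$ on functions is
$f(y) \mapsto t^{|S|} f(ty)$, which is compatible with this tensor product.
Moreover, $\mu_N$ permutes the points $z_k$ freely. Choose a nonzero vector
at one point in each $\mu_N$-orbit, and transport it to the other points of
that orbit. The tensor product of these vectors is a nonzero invariant. So
the space of homomorphisms is nonzero.
\end{proof}

\section{Linkage: combining the setups}\label{Sfinal}

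We use one general fact on highest weight modules, which needs no Casimir
operator; see \cite{RW} or \cite[Chapter 2]{MP}. Let $\mu \leq \la$. In the
category of modules in $\calo$ with all weights $\leq \la$, the module
$L(\mu)$ has a projective cover $P$. It has a finite Verma flag, in which
$M(\nu)$ occurs $[M(\nu) : L(\mu)]$ times for each $\nu \leq \la$.

\begin{proof}[Proof of Theorem \ref{Tmain}]
Proposition \ref{Pembed} shows that $(3) \Rightarrow (2)$, and
$(2) \Rightarrow (1)$ is clear. We show $(1) \Rightarrow (3)$ by induction
on $\hgt(\la - \mu)$. Let $\mu < \la$, and take $P$ as above.

The weight space $P_\la$ generates a submodule
$P' \cong M(\la)^{\oplus s}$, with $s > 0$. The quotient $P/P'$ has a flag
of modules $M(\nu)$, with $\nu < \la$ and $[M(\nu) : L(\mu)] > 0$. A
projection $P' \to M(\la)$ cannot extend to $P$, because $L(\la)$ is not a
quotient of $P$. Hence $\Ext^1_\calo(M(\nu), M(\la)) \neq 0$ for one of
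these $\nu$.

It follows that $H^1(\n^+, M(\la))_\nu \neq 0$, since otherwise $v_\nu$
would lift to a singular vector in every extension. By Propositions
\ref{Plie} and \ref{Pchain}, there is a Bethe chain from $\la$ to $\nu$. By
induction there is one from $\nu$ to $\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tdilate}]
By Theorem \ref{Tmain}, it suffices to treat one step of a Bethe chain. Let
$D = \sum_k \gamma_k[z_k]$ be a Bethe divisor for $(\la - \rho)/x$ in
$\C^\times$, of degree $\beta$. Take $\Lambda$ as in Proposition
\ref{Plocal}, and $\phi(x) := x^N$. Then
\[ \Lambda^\phi = \frac{N\la - \rho}{x}
- \sum_k \sum_{w^N = z_k} \frac{\gamma_k}{x - w}. \]
By the first two parts of that proposition,
$\sum_k \sum_{w^N = z_k} \gamma_k[w]$ is a Bethe divisor for
$(N\la - \rho)/x$. It has degree $N\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tcount}]
The first part is Proposition \ref{Pflat}(1). The second follows from
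Proposition \ref{Plocal} and from Proposition \ref{Pembed} with $\la = 0$.
For the third, \S \ref{Sex} shows that the maximal submodule of $M(0)$ is
the direct sum of the simple modules $M(-\alpha_i)$. So the second part
forces every $\gamma_k$ to be a simple root.
\end{proof}

For Theorem \ref{Tkk}, we need one more lemma.

\begin{lemma}\label{Lline}
If $\la + \C\chi \subset R_\beta$, then $\beta$ is a sum of positive roots
$\gamma$ for which $b^\chi_\gamma$ is degenerate. In particular,
$R_\beta \neq \h^*$.
\end{lemma}

\begin{proof}
In level zero, the operator $t^{-1} d_{(\la + t\chi)/x}$ on $K^\circ_\beta$
is not surjective onto homological degree zero. Hence neither is its limit
$d'_{\chi/x}$ as $t \to \infty$, nor is $\gr d'_{\chi/x}$. By Propositions
\ref{Ppbw} and \ref{Plie}, the cokernel of the last map is the part of
degree $\beta$ in $\Sym(\bigoplus_\gamma \coker b^\chi_\gamma)$.
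\end{proof}

\begin{proof}[Proof of Theorem \ref{Tkk}(1)--(3)]\hfill
\begin{enumerate}
\item A chain of the stated kind gives an embedding, by the definition of
the $P_\beta$. Conversely, take a Bethe chain from $\la$ to $\mu$ of
maximal length, and consider a step from $\nu$ to $\nu - \beta$. By
maximality, we are in Case 2 of the proof of Proposition \ref{Pembed}. So
the fibre of $Z_\beta \to \h^*$ over $\nu$ has dimension one.

By Proposition \ref{Pflat}(3), a component of $Z_\beta$ meeting this fibre
has an image of dimension at least $\dim \h - 1$. The image lies in
$R_\beta$ by Proposition \ref{Pembed}, and $R_\beta \neq \h^*$. So $\nu$
lies on a component of $R_\beta$ of codimension one.

\item By Theorem \ref{Tdilate}, the map $\la \mapsto N(\la + \rho) - \rho$
sends $R_\beta$ into $R_{N\beta} \neq \h^*$. It multiplies
$\la + \rho - \beta/2$ by $N$.

\item Let $H$ be an irreducible hypersurface in $R_\beta$, and fix $i$.

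Suppose first that $\la(h_i)$ is not constant on $H$. Then the points
$\la \in H$ at which it is a large integer are dense. At such a point,
$f_i$ acts locally nilpotently on $M(\la)/M(s_i \cdot \la)$, where
$s_i \cdot \la := s_i(\la + \rho) - \rho$. Put $\mu := \la - \beta$. By
$\mathfrak{sl}_2$-theory, $f_i^{\mu(h_i) + 1}$ kills the image of $v_\mu$
in this quotient. So $M(s_i \cdot \mu) \subset M(s_i \cdot \la)$. Hence
$s_i\beta \in Q^+$, and $s_i \cdot H \subset R_{s_i\beta}$.

Suppose next that $\la(h_i)$ is constant on $H$. Then $H$ is a hyperplane,
stable under translation by any $\chi$ with $\chi(h_i) = 0$. By Lemmas
\ref{Lpos} and \ref{Lline}, $\beta = k\alpha_i$. Then $H$ is given by
$(\la + \rho)(h_i) = k$.

Now reflect $H$ repeatedly. If the second case ever occurs, then $\beta$ is
a multiple of a real root $\gamma$, and $H$ is the hyperplane
$(\la + \rho - \beta/2)(\gamma^\vee) = 0$. Conversely, each such hyperplane
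lies in $R_\beta$, by reflecting from a simple root.

If the second case never occurs, then the Weyl group orbit of $\beta$ lies
in $Q^+$. We may replace $\beta$ by an element of minimal height in this
orbit, so that $\beta(h_i) \leq 0$ for all $i$. Suppose that
$\beta = \beta' + \beta''$, with nonempty supports that are disjoint and
not adjacent. Then the space of singular vectors of degree $\beta$ is the
tensor product of those of degrees $\beta'$ and $\beta''$. So
$R_\beta = R_{\beta'} \cap R_{\beta''}$. This has codimension at least two,
as the two sets are defined in disjoint variables. Hence the support of
$\beta$ is connected, and $\beta$ is an imaginary root by \cite[Theorem
5.4]{Ka}. \qedhere
\end{enumerate}
\end{proof}

\appendix
\section{Application: cycles in the Dynkin diagram}

We conclude by solving the Bethe equations along a cycle. This yields the
two remaining statements.

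\begin{proof}[Proof of Theorem \ref{Tkk}(4)]
If $A$ is symmetrizable, then $R_\beta$ lies in a finite union of
hyperplanes, by the determinant formula of \cite{KK}.

Suppose that $A$ is not symmetrizable, and put $c_{ij} := -a_{ij}$. Then
the diagram has a cycle, with vertices indexed by $\mathbb{Z}/n$, such that
\begin{equation}\label{Ecycle}
\prod_k c_{k,k+1} \neq \prod_k c_{k,k-1}.
\end{equation}
Choose a shortest such cycle. Then $n \geq 3$. Moreover, there are no
chords: a chord would split the cycle into two shorter ones, and one of
these would satisfy \eqref{Ecycle}. Put
\[ \beta := \sum_k \alpha_k, \qquad
\xi_k := (\la + \rho - \beta/2)(h_k), \qquad
u_k := \frac{y_k + y_{k+1}}{2(y_k - y_{k+1})}. \]
After multiplication by $y_k$, the equations \eqref{Ebethe} become
\begin{equation}\label{Elinear}
\xi_k + c_{k,k+1} u_k - c_{k,k-1} u_{k-1} = 0.
\end{equation}
By \eqref{Ecycle}, this system expresses the $u_k$ as independent linear
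forms in the $\xi_k$.

On the other hand, $y_k/y_{k+1} = (2u_k + 1)/(2u_k - 1)$. So as $y$ runs
over the tuples of distinct nonzero numbers, $u$ runs over a dense subset
of the zero set of
\[ P := \prod_k (2u_k + 1) - \prod_k (2u_k - 1). \]
This polynomial has degree $n - 1$. It is irreducible, because it equals
$2u_n(\Pi_+ - \Pi_-) + (\Pi_+ + \Pi_-)$, where
$\Pi_\pm := \prod_{k<n} (2u_k \pm 1)$ are coprime. By Theorem \ref{Tmain},
the closed set $R_\beta$ contains the hypersurface $P = 0$. So $P_\beta$
has an irreducible factor of degree $n - 1 \geq 2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pexample}]
Here $n = 3$, $c_{k,k+1} = 2$, and $c_{k,k-1} = 1$. The solution of
\eqref{Elinear} is $u_k = -(4\xi_k + 2\xi_{k-1} + \xi_{k-2})/7$. Hence
\[ P = 8 \sum_{k<l} u_k u_l + 2
= \frac{2}{7} \Big( 8 \sum_k \xi_k^2
+ 20 \sum_{k<l} \xi_k \xi_l + 7 \Big). \]
Since $\beta(h_k) = -1$, this is the case $N = 1$. The general case follows
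from Theorem \ref{Tdilate}.
\end{proof}

\end{document}
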